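\documentclass[a4paper]{amsart}
\usepackage{amssymb,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}
\newtheorem{claim}{Claim}[thm]
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\inv}{inv}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathfrak B}
\newcommand{\M}{\mathfrak M}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ev}[1]{\llbracket #1\rrbracket}
\newcommand{\rest}{\mathbin\upharpoonright}
\newcommand{\redub}{\mathrel{\hookrightarrow_B}}
\newcommand{\reduc}{\mathrel{\hookrightarrow_c}}

\title{Shelah's Main Gap fails for metric structures}
\author{Claude}
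\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morley's categoricity theorem is known to hold in continuous logic. We show that Shelah's Main Gap Theorem does not, and that its Borel reducibility counterpart fails as well.

There is a countable continuous theory that is $\omega$-stable and shallow, has neither the DOP nor the OTOP, and has $2^\lambda$ models of every density character $\lambda\ge\aleph_\omega$. For $\kappa=\kappa^{<\kappa}>\aleph_\omega$, the isomorphism relation of every countable first-order theory is Borel reducible to its isomorphism relation. There is also a complete theory of chains of $L^1$-spaces with finitely many models of density $\aleph_n$ for each $n<\omega$, and $2^\lambda$ models of density $\lambda$ for each $\lambda\ge\aleph_\omega$.

We find the dividing line that replaces Shelah's for Keisler randomizations, and we compute the spectrum, from $\aleph_\omega$ on, of the randomization of every countable complete theory. All the theorems are proved in ZFC.
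\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the number of models of a theory of metric structures, and about the complexity of telling these models apart.

For a countable complete first-order theory $T$, let $I(\lambda,T)$ be the number of isomorphism types of models of $T$ of size $\lambda$. In 1965 Morley \cite{Morl} proved that if $I(\lambda,T)=1$ for one uncountable $\lambda$, then the same is true for all of them. Shelah's classification theory grew out of this result and led to the following theorem. A theory is \emph{classifiable} if it is superstable and has neither the dimensional order property (DOP) nor the omitting types order property (OTOP).

\begin{fact}[{Main Gap; Shelah, \cite[XII, Theorem 6.1]{Sh90}}]\label{maingap}
Let $T$ be a countable complete first-order theory.
\begin{enumerate}
\item If $T$ is non-classifiable or deep, then $I(\lambda,T)=2^\lambda$ for every uncountable $\lambda$.
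\item If $T$ is classifiable and shallow, then $I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|)$ for every $\alpha>0$.
\end{enumerate}
\end{fact}

Hart, Hrushovski, and Laskowski \cite{HHL} later listed all the uncountable spectra. Friedman, Hyttinen, and Kulikov \cite{FHK} proposed to compare theories by the Borel reducibility, in the generalized Baire space $\kappa^\kappa$, of the relations $\cong_T$ of isomorphism between models of size $\kappa$. Moreno showed that Shelah's dividing line is visible there too. We write $\redub$ and $\reduc$ for Borel and continuous reducibility, and $\cc$ for $2^{\aleph_0}$.

\begin{fact}[{Borel reducibility Main Gap; Moreno, \cite[Theorem A]{Mor}}]\label{borelgap}
Let $\kappa=\lambda^+=2^\lambda$, where $2^{\cc}\le\lambda=\lambda^{\omega_1}$. If $T$ is classifiable and $T'$ is not, then ${\cong_T}\reduc{\cong_{T'}}$, and $\cong_{T'}$ is not Borel reducible to $\cong_T$.
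\end{fact}

Continuous logic \cite{BBHU} extends first-order logic to complete metric structures, such as Banach lattices and probability algebras. The size of such a structure is its density character, and for a continuous theory $I(\lambda,T)$ counts the models of density $\lambda$. Compactness, stability, forking, and orthogonality all carry over. So does Morley's theorem, by Ben Yaacov \cite{BY} and by Shelah and Usvyatsov \cite{SU}. The next step of the first-order program is the following.

\begin{quest}\label{mainq}
Do Facts \ref{maingap} and \ref{borelgap} hold for countable continuous theories?
\end{quest}

\subsection{Contributions}

We give a negative answer for both facts. Fact \ref{maingap} asserts a numerical dichotomy, and it also identifies the dividing line. Our first result concerns the dichotomy. It does not depend on how the DOP, the OTOP, or depth are defined in continuous logic.

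\begin{thma}
There is a countable complete continuous theory $T_*$ such that $I(\aleph_n,T_*)$ is finite for every $n<\omega$, and $I(\lambda,T_*)=2^\lambda$ for every $\lambda\ge\aleph_\omega$.
\end{thma}

The models of $T_*$ are classical objects. They are the preduals of chains of three abelian von Neumann algebras, the first one atomless and each of the others atomless over its predecessor.

The conclusion of Fact \ref{maingap} (1) fails for $T_*$. The conclusion of (2) fails at every $\alpha$ with $\beth_{\omega_1}(|\alpha|)\le 2^{\aleph_\alpha}$, that is, at every $\alpha$ at which it improves on the trivial bound $2^{\aleph_\alpha}$.

Our second result shows that the dividing line fails too, and that discarding small cardinals does not repair it. The \emph{randomization} $T^R$ of a first-order theory $T$ is the continuous theory of random variables with values in models of $T$ (see Section \ref{sec_rand}). Let $T_3$ be the theory of two equivalence relations $E_1\supseteq E_2$ such that there are infinitely many $E_1$-classes, each of them contains infinitely many $E_2$-classes, and each $E_2$-class is infinite.

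\begin{thmb}
The theory $T_3^R$ is $\omega$-stable and shallow, and it has neither the DOP nor the OTOP. Nevertheless:
\begin{enumerate}
\item $I(\lambda,T_3^R)=2^\lambda$ for every $\lambda\ge\aleph_\omega$, while $I(\aleph_n,T_3^R)=\cc$ for $0<n<\omega$.
\item If $\kappa=\kappa^{<\kappa}>\aleph_\omega$, then ${\cong_T}\redub{\cong_{T_3^R}}$ for every countable first-order theory $T$, classifiable or not.
\end{enumerate}
\end{thmb}

Theorem \ref{classifiable} gives the precise content of the first sentence. Our third result replaces Fact \ref{maingap} for all randomizations.

\begin{defn}\label{narrow}
A countable complete first-order theory is \emph{narrow} if it is $\omega$-stable, it does not have the DOP, and it satisfies the following. Suppose $M\prec M'$ are countable models, $a\in M'$ realizes a regular type over $M$, and $a$ dominates $M'$ over $M$. Then every family of pairwise orthogonal regular types over $M'$ that are orthogonal to $M$ is finite.
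\end{defn}

\begin{thmc}[Main Gap for randomizations]
Let $T$ be a countable complete first-order theory with infinite models. For every $\alpha\ge\omega$,
$$I(\aleph_\alpha,T^R)=\begin{cases}
|\alpha|^{\aleph_0}&\text{if $T$ is $\omega$-stable and non-multidimensional,}\\
2^{|\alpha|}&\text{if $T$ is narrow and multidimensional,}\\
2^{\aleph_\alpha}&\text{if $T$ is not narrow.}
\end{cases}$$
If $T$ is not $\omega$-stable or has the DOP, then $I(\lambda,T^R)=2^\lambda$ for every uncountable $\lambda$.
\end{thmc}

The table compares the two spectra, for $\alpha\ge\omega$, for four classifiable shallow theories.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||c||c|c||}
\hline
$T$ & $I(\aleph_\alpha,T)$ & $I(\aleph_\alpha,T^R)$\\
\hline
An infinite set & $1$ & $|\alpha|^{\aleph_0}$\\
Infinitely many infinite classes & $2^{|\alpha|}$ & $2^{|\alpha|}$\\
$T_3$ & $\min(2^{\aleph_\alpha},\beth_2(|\alpha|))$ & $2^{\aleph_\alpha}$\\
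Independent unary predicates & $\min(2^{\aleph_\alpha},|\alpha|^{\cc})$ & $2^{\aleph_\alpha}$\\
\hline
\end{tabular}
\end{center}

The three theorems have a common source. The models involved can be read as names, for forcing with a measure algebra, of structures that have a simple classification. Below $\aleph_\omega$ the components of these structures have only countably many isomorphism types. From $\aleph_\omega$ on, the set of those $n$ for which $\aleph_n$ occurs as a dimension in a component is a real number, and this real can be random. A set of $\lambda$ reals can then code an arbitrary structure of size $\lambda$.

One form of the problem is not settled here.

\begin{quest}
Let $T$ be a countable complete continuous theory. Must one of the two conclusions of Fact \ref{maingap} hold for all sufficiently large cardinals? If so, does it hold from $\aleph_\omega$ on?
\end{quest}

\subsection{Assumptions}
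We work in ZFC. All languages are countable, and first-order theories have infinite models. The hypothesis $\kappa^{<\kappa}=\kappa$ appears only in Section \ref{sec_borel}. Forcing is used as a language for measurable families of structures, and no consistency result is involved. We follow \cite{BBHU} for continuous logic, \cite{Jech} for Boolean-valued models, and \cite{Sh90,HM} for stability theory.

\subsection{Related work}
Shelah's list \cite[\S4]{Sh702} discusses several relatives of the Main Gap. Outside first-order logic, Main Gap theorems were proved by Hyttinen and Shelah \cite{HS} and by Grossberg and Lessmann \cite{GL}. In those settings regular types are available and the DOP remains the dividing line. Feldman and Moreno \cite{FM} have recently studied the question behind Fact \ref{borelgap} at inaccessible cardinals.

Randomizations were introduced by Keisler \cite{Kei} and recast in continuous logic by Ben Yaacov and Keisler \cite{BK}. Their close relation to Boolean-valued models goes back to these papers. Their separable models were studied by Andrews and Keisler \cite{AK}.

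The theory $T_*$ is a relative, with one more level, of the theories of $L_p(L_q)$-lattices of Henson and Raynaud \cite{HR}. The idea of treating an interval preserving operator as an integral in a Boolean-valued universe comes from Boolean-valued analysis; see \cite{Kus}. All our upper bounds rest on Maharam's classification of measure algebras. The last step of Theorem \ref{isothm} is the well-known $\omega_1$-approximation property of measure algebras, whose short proof we include.

\subsection{Outline}
In Section \ref{sec_alg} we collect what we need about measure algebras and introduce the coding by random reals. In Section \ref{sec_chain} we prove Theorem A. In Section \ref{sec_rand} we describe the models of a randomization, verify that $T_3^R$ is classifiable and shallow, and prove Theorem B (1). Theorem C is proved in Section \ref{sec_spectra}, and Theorem B (2) in Section \ref{sec_borel}.

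\section{Measure algebras}\label{sec_alg}

\subsection{Maharam invariants}
For an infinite cardinal $\kappa$, let $\M_\kappa$ be the measure algebra of $2^\kappa$. We write $\otimes$ for the independent product of probability algebras. A \emph{localizable algebra} is a Boolean algebra isomorphic to a direct product of probability algebras; no measure on it is distinguished. Such an algebra is complete, and forcing with it preserves cardinals because it is ccc below a dense set of conditions.

\begin{fact}[{Maharam; \cite[\S\S332--333]{Fre}}]\label{maharam}\hfill
\begin{enumerate}
\item Every atomless localizable algebra $\A$ is isomorphic to $\prod_\kappa\M_\kappa^{w(\kappa)}$ for a unique function $w$ whose values are $0$ or infinite cardinals.
\item If $\A$ is an atomless probability algebra, then $w(\kappa)\ne0$ for only countably many $\kappa$. These cardinals, together with the measures of the corresponding factors, determine $\A$ up to measure-preserving isomorphism and are determined by it.
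\item Let $\B$ be a complete subalgebra of a probability algebra $\A$. Over $\B$, the algebra $\A$ is a countable product of algebras of the forms $\B\rest b$ and $(\B\rest b)\otimes\M_\kappa$. Up to a measure-preserving isomorphism over $\B$, it is determined by the cardinals $\kappa$ and by one function in $L^1(\B)$ for each factor.
\end{enumerate}
\end{fact}

In (1) we write $\inv(\A)=w$, and we call the cardinals $\kappa$ with $w(\kappa)\neq0$ the \emph{Maharam types} of $\A$. The one-element algebra is allowed, with $w=0$. The density character of $L^1(\A)$ is $d(\A)=\sup_\kappa\kappa\cdot w(\kappa)$.

Let $\A$ be a complete subalgebra of a complete Boolean algebra $\B$. We say that $\B$ is \emph{atomless over} $\A$ if there is no $b\neq0$ with $\B\rest b=\{a\wedge b\mid a\in\A\}$. We write $\B/\dot G$ for the quotient of $\B$ by the generic filter on $\A$.

\begin{fact}[{Two-step iterations; see \cite[Chapter 16]{Jech}, \cite[\S552]{Fre5}}]\label{twostep}\hfill
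\begin{enumerate}
\item $\B$ is atomless over $\A$ if and only if $\A$ forces that $\B/\dot G$ is atomless.
\item Let $\A$ be a complete subalgebra of both $\B$ and $\B'$, and let $\bar b\in\B$ and $\bar b'\in\B'$ be finite tuples. If $\A$ forces $(\B/\dot G,\bar b)\cong(\B'/\dot G,\bar b')$, then $(\B,\bar b)$ and $(\B',\bar b')$ are isomorphic over $\A$.
\item A probability algebra $\A$ forces that $(\A\otimes\M_\kappa)/\dot G$ is isomorphic to the algebra $\M_\kappa$ of the extension.
\end{enumerate}
\end{fact}

\begin{lemma}\label{quotient}
Let $\A\subseteq\B$ be localizable algebras such that $\A$ is a complete subalgebra of $\B$ and $\B$ is atomless over $\A$. Then $\A$ forces that $\B/\dot G$ is a non-trivial atomless localizable algebra with $d(\B/\dot G)\le d(\B)$.
\end{lemma}

\begin{proof}
Partition $\B$ into at most $d(\B)$ elements $b$ such that $\B\rest b$ is a probability algebra. Then $\B/G$ is the product of those algebras $(\B\rest b)/G$ that are non-trivial. Apply Fact \ref{maharam} (3) to $\B\rest b$ and its subalgebra $\{a\wedge b\mid a\in\A\}$. Only factors of the second form occur, and they have $\kappa\le d(\B)$. By Fact \ref{twostep} (3), $(\B\rest b)/G$ is a countable product of algebras $\M_\kappa$ with $\kappa\le d(\B)$.
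\end{proof}

\subsection{Random codes}
Fix a countable relational language. By a \emph{basic formula} we mean an atomic formula, possibly an equality, or the negation of one. To each basic formula $\varphi$ and each tuple $\bar r$ of reals of the appropriate length assign a set $\langle\varphi,\bar r\rangle\subseteq\omega$ that contains $0$. We do this injectively, and continuously in $\bar r$.

\begin{defn}\label{codes}
Let $\lambda$ be an infinite cardinal, and let $\langle\dot r_\xi\mid\xi<\lambda\rangle$ be the standard $\M_\lambda$-names for $\lambda$ independent random reals. Let $E_\lambda$ be the set of pairs $e=(\psi,\bar\xi)$, where $\psi$ is an atomic formula and $\bar\xi$ is a tuple from $\lambda$ of the appropriate length. For a structure $A$ with domain $\lambda$, put
$$\dot x^A_e=\begin{cases}\langle\psi,\dot r_{\bar\xi}\rangle&\text{if }A\models\psi(\bar\xi),\\ \langle\neg\psi,\dot r_{\bar\xi}\rangle&\text{otherwise,}\end{cases}$$
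and let $\dot X_A$ be a name for $\{\dot x^A_e\mid e\in E_\lambda\}$.
\end{defn}

Thus $\dot X_A$ is forced to be a set of $\lambda$ subsets of $\omega$. For $S\subseteq\lambda$, let $A_S$ be a structure with domain $\lambda$ that is the disjoint union of $\lambda$ copies of $(\lambda,<,S)$.

\begin{lemma}\label{decode}
Let $\lambda$ be uncountable, and let $\sigma$ be an automorphism of the Boolean algebra $\M_\lambda$.
\begin{enumerate}
\item If $\Vdash\sigma\dot X_A=\dot X_B$, then $\Vdash A\cong B$.
\item If it is forced that $\sigma\dot X_{A_S}$ and $\dot X_{A_{S'}}$ have countable symmetric difference, then $S=S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reals $\dot r_\xi$ are forced to be distinct, and so are the reals $\sigma\dot r_\xi$. In the extension, the two sets are therefore the coded atomic diagrams of copies of the two structures whose domains are sets of reals. This gives (1).

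For (2), delete the countably many reals that are mentioned in the symmetric difference. The two copies become equal. All but countably many connected components of the resulting structure are isomorphic to $(\lambda,<,S)$, and the same holds for $S'$. Well-orders are rigid, so $S=S'$.
\end{proof}

\section{Chains of $L^1$-spaces}\label{sec_chain}

\subsection{The theory}
The language of $T_*$ is that of three real Banach lattices $X_0,X_1,X_2$ with linear contractions $\pi_1:X_1\to X_0$ and $\pi_2:X_2\to X_1$. We put $X_{-1}=\mathbb R$ and $\pi_0f=\|f^+\|-\|f^-\|$.

\begin{defn}
The theory $T_*$ says the following, for $i=0,1,2$.
\begin{enumerate}
\item[(a)] If $f,g\in X_i$ are positive, then $\|f+g\|=\|f\|+\|g\|$, $\pi_if\ge0$, and $\|\pi_if\|=\|f\|$.
\item[(b)] If $g\in X_{i-1}$ is positive, then $\inf_{f\ge0}\|\pi_if-g\|=0$.
\item[(c)] If $f\in X_i$ is positive and $0\le g\le\pi_if$, then
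$$\inf_{0\le h\le f}\bigl(\|\pi_ih-g\|+\|h\wedge(f-h)\|\bigr)=0.$$
\end{enumerate}
\end{defn}

These are conditions of continuous logic. By homogeneity the variables may be restricted to unit balls, and a quantifier over $0\le h\le f$ is expressed by the term $h^+\wedge f$.

A \emph{chain} is a sequence $\A_0\subseteq\A_1\subseteq\A_2$ of non-trivial localizable algebras such that $\A_{i-1}$ is a complete subalgebra of $\A_i$ and $\A_i$ is atomless over $\A_{i-1}$, where $\A_{-1}=\{0,1\}$. To a chain we associate the structure in which $X_i\cong L^1(\A_i)$ is the space of completely additive real functionals on $\A_i$, with the total variation norm, and $\pi_i$ is the restriction map. Its density character is $d(\A_2)$, and $d(\A_0)\le d(\A_1)\le d(\A_2)$.

\begin{lemma}\label{chains}
Up to isomorphism, the models of $T_*$ are the structures associated to chains. Two of these structures are isomorphic if and only if the chains are isomorphic.
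\end{lemma}

\begin{proof}
The structure associated to a chain clearly satisfies (a). For (b), let $g\ge0$. Any non-zero element of $\A_{i-1}$ below the support of $g$ carries a non-zero positive $f\in X_i$. After multiplying $f$ by a Radon--Nikod\'ym derivative, $\pi_if$ agrees with $g$ on the support of $\pi_if$. By exhaustion, $g$ is the restriction of a positive functional. Axiom (c) holds, with the infimum attained, by Maharam's lemma for relatively atomless extensions \cite[331B]{Fre}.

Conversely, consider a model of $T_*$. By Kakutani's theorem, the algebra $\A_i$ of bands of $X_i$ is localizable and $X_i$ is its space of completely additive functionals. Here a positive $f$ gives the band $B$ the value $\|P_Bf\|$, where $P_B$ is the band projection. Fix $i$ and write $\pi=\pi_i$. For a band $B$ of $X_{i-1}$ let
$$B^*=\{f\in X_i\mid\pi|f|\in B\}.$$
This is a closed ideal, hence a band. By (a), $B^*\cap(B^\perp)^*=\{0\}$.

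Let $f\ge0$ and $g=P_B\pi f$. By (c), there are $0\le h_n\le f$ with $\pi h_n\to g$. Since $(h_n-h_m)^+\le h_n\wedge(f-h_m)$, axiom (a) gives
$$\|(h_n-h_m)^+\|\le\|\pi h_n\wedge(\pi f-\pi h_m)\|\longrightarrow\|g\wedge(\pi f-g)\|=0.$$
So $h=\lim h_n$ exists, $h\in B^*$, and $f-h\in(B^\perp)^*$. It follows that $B\mapsto B^*$ preserves complements and that $\pi P_{B^*}=P_B\pi$. The map also preserves arbitrary intersections, and it is injective by (b). It is therefore a complete embedding of $\A_{i-1}$ into $\A_i$, under which $\pi$ becomes the restriction map.

Suppose that $b\ne0$ and $\A_i\rest b=\{a\wedge b\mid a\in\A_{i-1}\}$. Then $\pi$ is isometric on the functionals carried by $b$. Take such a functional $f>0$ and let $g=\pi f/2$. If $0\le h\le f$ and $\pi h$ is close to $g$, then $h$ is close to $f/2$, so $\|h\wedge(f-h)\|$ is close to $\|f\|/2$. This contradicts (c). Thus the algebras $\A_i$ form a chain.

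Both constructions are canonical, which proves the last assertion.
\end{proof}

\subsection{Below $\aleph_\omega$}

\begin{prop}\label{finite}
For every $n<\omega$, the theory $T_*$ has finitely many models of density at most $\aleph_n$. It has exactly one separable model, and so it is complete.
\end{prop}

\begin{proof}
Let $F$ be the finite set of functions from $\{\aleph_0,\dots,\aleph_n\}$ to $\{0,\aleph_0,\dots,\aleph_n\}$. Consider a chain with $d(\A_2)\le\aleph_n$. By Lemma \ref{quotient} and Fact \ref{maharam} (1), the Boolean values
$$b_w=\ev{\inv(\A_2/\dot G_1)=w}\in\A_1\qquad(w\in F)$$
form a finite partition of $\A_1$. Here $\dot G_i$ is the generic filter on $\A_i$, and pieces of a partition may be zero. For the same reason, the Boolean values
$$a_u=\ev{\forall w\in F\ \inv((\A_1/\dot G_0)\rest b_w)=u(w)}\in\A_0\qquad(u:F\to F)$$
form a finite partition of $\A_0$. There are finitely many possibilities for the function $u\mapsto\inv(\A_0\rest a_u)$. We show that it determines the chain.

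Suppose that a second chain gives the same function. By Fact \ref{maharam} (1) we may identify $(\A_0,(a_u)_u)$ with $(\A'_0,(a'_u)_u)$. By the same fact applied in the extension, $\A_0$ forces that $(\A_1/\dot G_0,(b_w)_w)$ and $(\A'_1/\dot G_0,(b'_w)_w)$ are isomorphic. By Fact \ref{twostep} (2) we may identify $(\A_1,(b_w)_w)$ with $(\A'_1,(b'_w)_w)$ over $\A_0$. Now $\A_1$ forces $\A_2/\dot G_1\cong\A'_2/\dot G_1$, so $\A_2$ and $\A'_2$ are isomorphic over $\A_1$.

When $n=0$, a non-trivial algebra has only one possible invariant. So only one $b_w$ and one $a_u$ are non-zero, and the function above is the same for all chains. Completeness follows by the L\"owenheim--Skolem theorem.
\end{proof}

\subsection{From $\aleph_\omega$ on}

\begin{prop}\label{manychains}
If $\lambda\ge\aleph_\omega$, then $I(\lambda,T_*)=2^\lambda$.
\end{prop}

\begin{proof}
Let $A$ be a structure with domain $\lambda$, and let $\B=\M_\lambda\otimes\M_\omega$. Put
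$$\A_0=\M_\lambda,\qquad \A_1=\prod_{e\in E_\lambda}\B,\qquad \A_2^A=\prod_{e\in E_\lambda}\prod_{k<\omega}\bigl(\B\rest\ev{k\in\dot x^A_e}\bigr)\otimes\M_{\aleph_k},$$
with the diagonal embeddings. The second embedding is injective because $0\in\dot x_e^A$ is forced. This is a chain, and $d(\A^A_2)=\lambda$ since $\lambda\ge\aleph_\omega$.

A generic filter $G_1$ on $\A_1$ concentrates on one factor $e$. By Fact \ref{twostep} (3), the Maharam types of $\A^A_2/G_1$ are then the cardinals $\aleph_k$ with $k\in x_e^A$. Hence, in the extension by $\A_0$, the set $X_A$ consists exactly of those $x\subseteq\omega$ such that
\begin{quote}
some non-zero element of $\A_1/G_0$ forces that the set of Maharam types of $\A^A_2/\dot G_1$ is $\{\aleph_k\mid k\in x\}$.
\end{quote}
This description mentions only the chain. So an isomorphism between the chains of $A$ and $B$ restricts to an automorphism $\sigma$ of $\M_\lambda$ with $\Vdash\sigma\dot X_A=\dot X_B$. By Lemma \ref{decode} (2), the chains of the structures $A_S$, for $S\subseteq\lambda$, are pairwise non-isomorphic.
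\end{proof}

Lemma \ref{chains} and Propositions \ref{finite} and \ref{manychains} prove Theorem A.

\section{Randomizations}\label{sec_rand}

\subsection{Models as names}
Let $T$ be a countable complete first-order theory. A model of $T^R$ consists of an atomless probability algebra $(\A,\mu)$ of \emph{events}, a complete metric space $K$ of \emph{random elements}, and a map $\bar a\mapsto\ev{\varphi(\bar a)}$ from tuples of $K$ to $\A$ for each first-order formula $\varphi$. These maps respect the connectives and give value $1$ to the consequences of $T$. The metric on $K$ is $\mu\ev{a\ne b}$.

\begin{fact}[{Ben Yaacov--Keisler, \cite{BK}}]\label{bk}
The theory $T^R$ is complete and has quantifier elimination. If $T$ is $\omega$-stable, then so is $T^R$. The models of $T^R$ are the structures as above in which every event has the form $\ev{a=b}$, and in which for all $\varphi$ and $\bar b$ there is $a$ with $\ev{\varphi(a,\bar b)}=\ev{\exists x\varphi(x,\bar b)}$.
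\end{fact}

Let $\A$ be an atomless probability algebra, and let $\dot N$ be an $\A$-name for a model of $T$. Take for $K$ the names of elements of $\dot N$, modulo forced equality. By the mixing lemma and the maximal principle this gives a model of $T^R$, which we denote by $(\A,\dot N)$. The space $K$ is complete because, by the Borel--Cantelli lemma, a fast Cauchy sequence is forced to be eventually constant.

\begin{lemma}\label{names}
Every model of $T^R$ has the form $(\A,\dot N)$. Two models $(\A,\dot N)$ and $(\A',\dot N')$ are isomorphic if and only if there is a measure-preserving isomorphism $\sigma:\A\to\A'$ with $\Vdash\sigma\dot N\cong\dot N'$. The density of $(\A,\dot N)$ is at most $\lambda$ if and only if $d(\A)\le\lambda$ and $\Vdash|\dot N|\le\lambda$.
\end{lemma}

\begin{proof}
Given a model $(\A,K)$, let $\dot N$ name the quotient $K/\dot G$. Since existential formulas have witnesses, $\ev{\varphi(\bar a)}$ is the Boolean value of $\dot N\models\varphi(\bar a)$. A witness for
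$$(c=d\wedge x=a)\vee(c\ne d\wedge x=b)$$
agrees with $a$ on the event $\ev{c=d}$ and with $b$ off it. So $K$ is closed under finite mixtures and, being complete, under countable ones. Every name for an element of $\dot N$ is a countable mixture of elements of $K$. This proves the first assertion, and the second follows by the maximal principle.

A dense subset of $K$ is forced to map onto $\dot N$. Conversely, if $\lambda$ names are forced to exhaust $\dot N$, then their finite mixtures along a dense set of events are dense in $K$.
\end{proof}

We obtain the following general bounds.

\begin{lemma}\label{lower}
Let $\alpha>0$.
\begin{enumerate}
\item $I(\aleph_\alpha,T^R)\ge(|\alpha|+2)^{\aleph_0}$.
\item If $\M_\omega$ forces $I(\aleph_\alpha,T)\ge\nu$, then $I(\aleph_\alpha,T^R)\ge\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact \ref{maharam} (2), there are $(|\alpha|+2)^{\aleph_0}$ atomless probability algebras of density at most $\aleph_\alpha$. Pairing each with a fixed model of size $\aleph_\alpha$ gives (1).

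For (2), take names $\dot N_i$, $i<\nu$, for models of size $\aleph_\alpha$ that are forced to be pairwise non-isomorphic. For each $i$ and each of the $\cc$ automorphisms $\sigma$ of $\M_\omega$, at most one $j$ satisfies $\Vdash\sigma\dot N_i\cong\dot N_j$. This proves (2) when $\nu>\cc$. Otherwise (1) applies.
\end{proof}

\begin{lemma}\label{upper}
Let $\alpha>0$ and let $C$ be a set. Suppose that there is a construction $f\mapsto N_f$, definable from ground model parameters, with the following property. In every extension by a probability algebra, each model of $T$ of size at most $\aleph_\alpha$ is isomorphic to $N_f$ for some function $f$ from $C$ to the cardinals $\le\aleph_\alpha$. Then
$$I(\aleph_\alpha,T^R)\le(|\alpha|+2)^{|C|+\aleph_0}.$$
\end{lemma}

\begin{proof}
Let $\nu=|C|+\aleph_0$. Given $(\A,\dot N)$ of density $\aleph_\alpha$, choose a name $\dot f$ with $\Vdash\dot N\cong N_{\dot f}$. For each $c\in C$, only countably many events $\ev{\dot f(c)=\theta}$ are non-zero. Let $\B$ be the complete subalgebra generated by all these events.

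The pair $(\B,\dot f)$ is determined by the labels $(c,\theta)$ of the non-zero events and by the measures of their finite intersections. This leaves at most $(|\alpha|+2)^\nu$ possibilities. By Fact \ref{maharam} (3), there are at most $(|\alpha|+2)^{\aleph_0}\cdot\nu^{\aleph_0}$ possibilities for $\A$ over $\B$. By Lemma \ref{names}, these data determine the model.
\end{proof}

\subsection{A classifiable shallow theory}
In a model of $T_3$, let $E_0$ be the trivial equivalence relation and let $E_3$ be equality. The theory $T_3$ has quantifier elimination.

We work in a large model of $T_3^R$. For a submodel $M=(\A,K)$, let $N_M$ name the set of values of the elements of $K$. It is forced to be a model of $T_3$. The \emph{level} $\ell(a/M)$ of a random element $a$ is the name for the largest $j\le3$ such that the $E_j$-class of $a$ meets $N_M$.

We shall use the following global types. They are complete by quantifier elimination.
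\begin{itemize}
\item The type $p_{\rm coin}$ of an event $y$ with $\mu(y\wedge v)=\mu(v)/2$ for all events $v$. It is definable over $\emptyset$.
\item For $j\le2$ and a random element $b$, the type $p_{j,b}$ of a random element $x$ with $\ev{xE_jb}=1$ and $\ev{xE_{j+1}c}=0$ for all $c$. It is definable over $b$.
\end{itemize}

\begin{lemma}\label{nonorth}
Let $M=(\A,K)$ be a model, and let $D$ be a set of events and random elements.
\begin{enumerate}
\item If $\dcl(M\cup D)$ contains an event outside $\A$, then $\tp(D/M)\not\perp p_{\rm coin}$.
\item If $a\in D$, $b\in K$, $j\le2$, and $\ev{\ell(a/M)=j\wedge aE_jb}\ne0$, then $\tp(D/M)\not\perp p_{j,b}$.
\item If neither of these hypotheses holds, then $D\subseteq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be such an event, and put $f=1_v-\mathbb E(1_v\mid\A)\ne0$. Choose an event $y$ whose conditional probability over $\A$ and $v$ is $(1+f)/2$. Then $y$ realizes $p_{\rm coin}\rest M$. On the other hand,
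$$\mu(y\wedge v)-\tfrac12\mu(v)=\tfrac12\textstyle\int f^2\,d\mu>0,$$
so $y$ forks with $D$ over $M$.

(2) Let $u$ be the event in the hypothesis, and let $c_0$ realize $p_{j,b}\rest(M\cup D)$. Let $c$ agree with $a$ on $u$ and with $c_0$ off $u$. Then $c$ realizes $p_{j,b}\rest M$. Since $\ev{c=a}\ge u$, it forks with $D$ over $M$.

(3) The events of $D$ lie in $\A$. A random element $a\in D$ is forced to have level $3$, so the events $\ev{a=b}$, for $b\in K$, have supremum $1$. They all lie in $\A$. Hence $a$ is a mixture of elements of $K$ along a partition in $\A$, and $a\in K$.
\end{proof}

\begin{thm}\label{classifiable}
The theory $T_3^R$ is $\omega$-stable and has the following properties.
\begin{enumerate}
\item {\bf No DOP.} If $M_1$ and $M_2$ are models independent over a model $M_0$, then $\dcl(M_1\cup M_2)$ is a model, which is therefore prime and minimal over $M_1\cup M_2$. Every non-algebraic type over it is non-orthogonal to $M_1$ or to $M_2$.
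\item {\bf No OTOP.} Every model realizes every type in finitely many variables over a finite subset. In particular, no relation $\exists\bar z\,p(\bar z,\bar x,\bar y)$, with $p$ a partial type in finitely many variables, defines arbitrarily long linear orders in models.
\item {\bf Shallow.} There is no strictly increasing chain of models $M_0\prec\dots\prec M_4$ with $\tp(M_{k+2}/M_{k+1})\perp M_k$ for $k\le2$.
\end{enumerate}
\end{thm}

\begin{proof}
The $\omega$-stability is given by Fact \ref{bk}.

(1) A union of two submodels of a model of $T_3$ is a model of $T_3$. Let $\A$ be the complete algebra generated by the events of $M_1$ and $M_2$ and by the events $\ev{\varphi(\bar a)}$ with $\bar a$ from $M_1\cup M_2$. Let $K$ consist of the mixtures, along partitions in $\A$, of random elements of $M_1\cup M_2$. Then $M=(\A,K)$ is a model, it equals $\dcl(M_1\cup M_2)$, and $N_M=N_{M_1}\cup N_{M_2}$ is forced. By the last equality, $b$ in Lemma \ref{nonorth} (2) can be taken in $M_1\cup M_2$. So a non-algebraic type over $M$ is non-orthogonal to $p_{\rm coin}$ or to some $p_{j,b}$ with $b\in M_1\cup M_2$.

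(2) By quantifier elimination, the type of a finite tuple is a probability distribution on a finite set. This set consists of the pairs formed by a $T_3$-type for the random elements and an assignment of truth values to the events. To realize an extension of the type, split each of the corresponding finitely many events in the prescribed proportions, and choose witnesses on each piece. Thus $\exists\bar z\,p(\bar z,\bar a,\bar b)$ depends only on $\tp(\bar a,\bar b)$. By the Erd\H os--Rado theorem, a long enough order defined in this way would contradict stability.

(3) Suppose that there is such a chain, and write $N_k$ for $N_{M_k}$. By Lemma \ref{nonorth} (1), the models $M_1,\dots,M_4$ have the same events. By Lemma \ref{nonorth} (2), applied with $b\in M_k$, the following is forced for $k\le2$:
\begin{quote}
if $a\in N_{k+2}\setminus N_{k+1}$ has level $j$ over $M_{k+1}$, then the $E_j$-class of $a$ does not meet $N_k$.
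\end{quote}
That class does meet $N_{k+1}$, so it contains an element of $N_{k+1}\setminus N_k$ whose level over $M_k$ is less than $j$. By induction on $k\le3$, every element of $N_{k+1}\setminus N_k$ has level at least $k$ over $M_k$. Such an element has level at most $2$. So $N_4=N_3$ is forced, and $M_4=M_3$ by Lemma \ref{nonorth} (3).
\end{proof}

\subsection{The isomorphism theorem}

\begin{defn}\label{defM}
Let $\lambda\ge\aleph_\omega$ and let $A$ be a structure with domain $\lambda$. Let $\dot N_A$ be the $\M_\lambda$-name for the set of triples $(e,k,\gamma)$, with $e\in E_\lambda$ and $k<\omega$, such that
$$\gamma<\omega,\qquad\text{or}\qquad k\in\dot x^A_e\text{ and }\gamma<\omega_{k+1}.$$
Two triples are $E_1$-equivalent if they have the same $e$, and $E_2$-equivalent if they have the same $e$ and $k$. We put $\mathcal M(A)=(\M_\lambda,\dot N_A)$.
\end{defn}

This is a model of $T_3^R$ of density $\lambda$. In the extension, $X_A$ can be read off the isomorphism type of $N_A$. Its members are the sets
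$$\{k\mid Z\text{ contains an $E_2$-class of size }\aleph_{k+1}\},$$
where $Z$ ranges over the $E_1$-classes. By Lemma \ref{names},
\begin{equation}\label{recover}
\mathcal M(A)\cong\mathcal M(B)\ \text{ implies }\ \Vdash\sigma\dot X_A=\dot X_B\text{ for some automorphism $\sigma$ of }\M_\lambda.
\end{equation}

\begin{cor}\label{T3spectrum}
$I(\lambda,T_3^R)=2^\lambda$ for $\lambda\ge\aleph_\omega$, and $I(\aleph_n,T_3^R)=\cc$ for $0<n<\omega$.
\end{cor}

\begin{proof}
The first assertion follows from (\ref{recover}) and Lemma \ref{decode} (2). For the second, an $E_1$-class of size at most $\aleph_n$ is determined by the number of its $E_2$-classes of each of the sizes $\aleph_0,\dots,\aleph_n$. The set $C$ of these finite lists of cardinals is countable and is not changed by the forcing. A model of $T_3$ is determined by the number of its $E_1$-classes of each kind. Apply Lemmas \ref{lower} (1) and \ref{upper}.
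\end{proof}

Non-isomorphic structures may become isomorphic after forcing. We prevent this by adding the countable sequences of the ground model. Suppose $\lambda^{\aleph_0}=\lambda$. For a structure $A$ with domain $\lambda$, let $A^+$ consist of $A$, a unary predicate for $A$, one new point for each $s\in\lambda^\omega$, and binary relations $P_n$ such that $P_n(s,\xi)$ holds exactly when $s(n)=\xi$. We identify the domain of $A^+$ with $\lambda$ by a fixed bijection.

\begin{thm}\label{isothm}
Let $\lambda=\lambda^{\aleph_0}\ge\aleph_\omega$. For structures $A$ and $B$ with domain $\lambda$,
$$A\cong B\iff\mathcal M(A^+)\cong\mathcal M(B^+).$$
\end{thm}

\begin{proof}
An isomorphism from $A$ to $B$ extends to one from $A^+$ to $B^+$, which is a permutation of $\lambda$. Permuting the random reals accordingly gives a measure-preserving automorphism $\sigma$ of $\M_\lambda$ with $\Vdash\sigma\dot N_{A^+}\cong\dot N_{B^+}$.

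Conversely, suppose that the two models are isomorphic. By (\ref{recover}) and Lemma \ref{decode} (1), $A^+\cong B^+$ is forced. So there is a name $\dot h$ for an isomorphism from $A$ to $B$ such that, for each $s\in\lambda^\omega$ of the ground model, $\dot h\circ s$ is forced to be in the ground model. It is enough to find a non-zero event that decides all the values of $\dot h$.

For a countable $t\subseteq\lambda$, the non-zero events $\ev{\dot h\rest t=g}$, with $g$ in the ground model, form a partition $\mathcal P_t$. Let $m(t)>0$ be the largest measure of one of its pieces. If $t\subseteq t'$, then $\mathcal P_{t'}$ refines $\mathcal P_t$, so $m(t')\le m(t)$. Since a countable union of countable sets is countable, $m$ attains its minimum at some $t_0$.

Only finitely many pieces of $\mathcal P_{t_0}$ have measure $m(t_0)$. For each countable $t\supseteq t_0$, at least one of them is still a piece of $\mathcal P_t$. The sets $t$ are directed, so one of these pieces belongs to every such $\mathcal P_t$. This piece decides $\dot h$.
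\end{proof}

\section{The spectra of randomizations}\label{sec_spectra}

In this section $T$ is a countable complete first-order theory. We use the following parts of classification theory.

\begin{fact}[{Shelah, \cite[Chapters XI--XIII]{Sh90}; see also \cite{HM,HHL,BLS}}]\label{classical}\hfill
\begin{enumerate}
\item Superstability, $\omega$-stability, the DOP, and the OTOP are absolute under forcing.
\item If $T$ is classifiable and $(M_i)_{i\in J}$ are countable models, independent over a common elementary submodel, then there is a model of size $|J|+\aleph_0$ that contains their union and is atomic over it.
\item Let $T$ be $\omega$-stable without the DOP, and let $M\prec N$ with $M$ countable. Then $N$ is prime over an independent tree of countable models with root $M$. Each other node is prime over its predecessor and a realization of a strongly regular type, and this type is orthogonal to the predecessor's predecessor when there is one.
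\item If $T$ is $\omega$-stable and $a$, $b$ realize non-orthogonal strongly regular types over a model $M$, then the prime models over $Ma$ and $Mb$ are isomorphic over $M$.
\end{enumerate}
\end{fact}

In an $\omega$-stable theory, forcing adds no types over a countable set. Regularity, orthogonality, and domination over such sets can be tested in a countable model saturated over them, so they are absolute as well.

\subsection{Theories that are not $\omega$-stable or have the DOP}

\begin{prop}\label{wild}
If $T$ is non-classifiable or is not $\omega$-stable, then $I(\lambda,T^R)=2^\lambda$ for every uncountable $\lambda$.
\end{prop}

\begin{proof}
If $T$ is non-classifiable, then it remains so after forcing with $\M_\omega$, and we apply Fact \ref{maingap} and Lemma \ref{lower} (2). Suppose that $T$ is classifiable and not $\omega$-stable. Fix a countable model $M$ and a continuous injection $x\mapsto p_x$ of $2^\omega$ into $S_1(M)$.

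\begin{claim}
There is a perfect set $P\subseteq2^\omega$ such that the following holds in every forcing extension. For each infinite $X\subseteq P$ there is a model $N\succ M$ of size $|X|$ with $X=\{y\in P\mid N\text{ realizes }p_y\}$.
\end{claim}

\begin{proof}
By a Henkin construction, choose countable models $M_x\succ M$ realizing $p_x$, with elementary diagrams that depend on $x$ in a Borel way. For a tuple $\bar x$ of $n\ge 1$ distinct reals, let $D_{\bar x}$ be the union of copies of the models $M_{x_i}$ that are independent over $M$. Let $R_n$ be the set of pairs $(\bar x,y)$ such that some consistent formula over $D_{\bar x}$ implies $p_y$.

The set $R_n$ is analytic, and for each $\bar x$ it contains $(\bar x,y)$ for only countably many $y$. So it is meager. By Mycielski's theorem \cite[19.1]{Kech}, there is a perfect set $P$ such that no tuple of distinct elements of $P$ lies in any $R_n$. This property of $P$ is $\mathbf\Pi^1_1$, so it holds in forcing extensions.

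Given $X\subseteq P$, let $N$ be atomic over independent copies of the models $M_x$, $x\in X$. If $N$ realizes $p_y$, then the isolating formula shows that $(\bar x,y)\in R_n$ for some $n$ and some $\bar x$ from $X$. For $y\in P$ this implies $y\in X$.
\end{proof}

Identify $P$ with $\mathcal P(\omega)$ by a homeomorphism. For an uncountable $\nu$ and $S\subseteq\nu$, apply the claim to the $\M_\nu$-name $\dot X_{A_S}$. We obtain a model $(\M_\nu,\dot N_S)$ of density $\nu$, with countably many constants for the elements of $M$. By Lemma \ref{decode} (2), these $2^\nu$ expanded models are pairwise non-isomorphic. A model of density $\nu$ has at most $\nu^{\aleph_0}$ expansions by countably many constants. Hence:
\begin{quote}
$(*)$ if $\nu^{\aleph_0}<2^\nu$, then $T^R$ has $2^\nu$ models of density $\nu$ with algebra of events $\M_\nu$.
\end{quote}

It remains to treat the case $\lambda^{\aleph_0}=2^\lambda$. By Lemma \ref{lower} (1) we may assume that $2^\lambda>\cc$. Let $\nu\le\lambda$ be least with $\nu^{\aleph_0}=2^\lambda$. Then $\nu>\cc$, and $\theta^{\aleph_0}<\nu$ for all $\theta<\nu$. Since $\nu^{\aleph_0}>\nu$, the cofinality of $\nu$ is $\omega$. Choose an increasing sequence of uncountable cardinals $\nu_n=\nu_n^{\aleph_0}$ with supremum $\nu$.

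For each $n$, pick one of the models that $(*)$ gives for $\nu_n$, and give it weight $2^{-n-2}$. Add a fixed model of density $\lambda$ with algebra $\M_\omega$, with weight $1/2$. The weighted product of the algebras, with the mixture of the names, is a model of density $\lambda$. Each factor is recovered from its Maharam type. So there are at least $\prod_n2^{\nu_n}\ge\nu^{\aleph_0}=2^\lambda$ models.
\end{proof}

\subsection{Dimensions}
For the rest of this section, $T$ is $\omega$-stable and does not have the DOP. The next lemma is a standard computation.

\begin{lemma}\label{dimensions}
Let $M\prec M'$ be countable, and let $a\in M'$ realize a regular type $p$ over $M$ and dominate $M'$ over $M$. Let $(M_i,a_i)_{i\in J}$ be uncountably many copies of $(M',a)$, independent over $M$. For each $i$, let the $q_{i,k}$ be pairwise orthogonal regular types over $M_i$ that are orthogonal to $M$, and let $I_{i,k}$ be an uncountable Morley sequence in $q_{i,k}$. Let $N$ be prime over all the $M_i$ and $I_{i,k}$.

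Then $p$ and the types $q_{i,k}$ are pairwise orthogonal, and their dimensions in $N$ are $|J|$ and $|I_{i,k}|$. Every regular type of uncountable dimension in $N$ is non-orthogonal to one of them, and has the same dimension.
\end{lemma}

\begin{proof}
A type over $M_i$ that is orthogonal to $M$ is orthogonal to every set independent from $M_i$ over $M$. This gives the orthogonality, and it shows that the Morley sequences are independent over $\bigcup_iM_i$.

Let $D$ be the union of all the $M_i$ and $I_{i,k}$, and let $r$ be a stationary regular type over a finite $\bar c\in N$. Over a countable subset of $D\cup\bar c$ that contains $M$ and $\bar c$, the rest of $D$ is built by successive independent realizations of $\tp(M'/M)$ and of the $q_{i,k}$. The type $r$ is non-orthogonal to at most one of these. Only the realizations of that one can fork with a Morley sequence in $r$. Finally, $N$ is prime over $D\cup\bar c$, so it contains no uncountable indiscernible set over $D\cup\bar c$. This gives the upper bounds on the dimensions. The lower bounds are clear, and non-orthogonal regular types have the same dimension when one of the two dimensions is uncountable.
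\end{proof}

\subsection{Theories that are not narrow}

\begin{prop}\label{notnarrow}
If $T$ is not narrow, then $I(\lambda,T^R)=2^\lambda$ for every $\lambda\ge\aleph_\omega$.
\end{prop}

\begin{proof}
Fix $M\prec M'$, $a$, and pairwise orthogonal types $q_k$, $k<\omega$, that violate Definition \ref{narrow}. Work in an extension by $\M_\lambda$, and let $X$ be a set of $\lambda$ non-empty subsets of $\omega$. Let $N(X)$ be the model of Lemma \ref{dimensions} with one copy $(M_x,a_x)$ for each $x\in X$, and with a Morley sequence of length $\aleph_{k+1}$ in the copy $q_{x,k}$ of $q_k$ for each $k\in x$. Its size is $\lambda$.

\begin{claim}
If $N(X)\cong N(Y)$, then $X$ and $Y$ have countable symmetric difference.
\end{claim}

\begin{proof}
Identify the two models, and mark the objects of the second presentation with a star. Let $M''$ be a countable elementary submodel containing $M\cup M^*$. After removing countably many $x$, the remaining models $M_x$ are jointly independent from $M''$ over $M$. Call these $x$ \emph{good}, and define good $y\in Y$ in the same way. The tuples $a_x$, for good $x$, are independent over $M''$. For such $x$, the tuple $a_x$ realizes a regular type over $M''$ and dominates $M_x$ over $M''$, and $q_{x,k}\perp M''$.

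Let $x$ be good and $k\in x$. The type $q_{x,k}$ has dimension $\aleph_{k+1}$ and is orthogonal to $M^*$. By Lemma \ref{dimensions}, it is non-orthogonal to $q^*_{y,k}$ for some $y$ with $k\in y$. Each $q^*_{y,k}$ arises in this way from at most one $x$. So, for all but countably many $x$, all the sets $y$ that arise are good.

When $x$ and $y$ are both good, the non-orthogonality implies that $M_x$ forks with $M^*_y$ over $M''$. By domination, $a_x$ forks with $a^*_y$ over $M''$. Regular types have weight one, so $a_x$ forks with $a_y^*$ for at most one good $y$, and conversely. Forking is thus a partial matching between the good elements of $X$ and of $Y$. We have shown that all but countably many $x$ are matched to some $y\supseteq x$. By symmetry, all but countably many $y$ are matched to some $x\supseteq y$. The claim follows.
\end{proof}

By the claim and Lemmas \ref{names} and \ref{decode} (2), the models $(\M_\lambda,N(\dot X_{A_S}))$, for $S\subseteq\lambda$, are pairwise non-isomorphic.
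\end{proof}

\subsection{Narrow theories}

\begin{prop}\label{isnarrow}
Let $T$ be narrow and $\alpha\ge\omega$. Then $I(\aleph_\alpha,T^R)$ is $2^{|\alpha|}$ if $T$ is multidimensional, and $|\alpha|^{\aleph_0}$ otherwise.
\end{prop}

\begin{proof}
Let $M$ be the prime model of $T$. For each of the countably many strongly regular types $p$ over $M$, let $M_p$ be prime over $M$ and a realization $a$ of $p$. Fix a maximal family $q_{p,1},\dots,q_{p,m_p}$ of pairwise orthogonal strongly regular types over $M_p$ that are orthogonal to $M$. It is finite because $T$ is narrow.

Let $M_2$ be prime over $M_p$ and a realization of some $q_{p,j}$. We claim that no regular type $r$ over $M_2$ is orthogonal to $M_p$. Otherwise, let $M'$ be prime over $\omega$ copies of $M_2$ that are independent over $M_p$. Since $q_{p,j}\perp M$, the tuple $a$ dominates $M'$ over $M$. The copies of $r$ are pairwise orthogonal and orthogonal to $M$, which contradicts narrowness.

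These statements remain true in forcing extensions. There, a tree as in Fact \ref{classical} (3) with root $M$ has at most two levels above the root. By Fact \ref{classical} (4), the part of the tree that starts at a node of the first level is determined by a type $p$ and by the number of successors that correspond to each $q_{p,j}$. Let $C$ be the set of tuples $(p,\theta_1,\dots,\theta_{m_p})$, where the $\theta_j\le\aleph_\alpha$ are cardinals. By the uniqueness of prime models, a model of size at most $\aleph_\alpha$ is determined by the number of first-level nodes of each kind $c\in C$. So Lemma \ref{upper} applies.

If $T$ is non-multidimensional, then every $m_p$ is $0$ and $C$ is countable. Lemmas \ref{upper} and \ref{lower} (1) give $I(\aleph_\alpha,T^R)=|\alpha|^{\aleph_0}$.

If $T$ is multidimensional, then some $m_p$ is positive and $|C|=|\alpha|$, so $I(\aleph_\alpha,T^R)\le2^{|\alpha|}$. For $S\subseteq\alpha$, apply Lemma \ref{dimensions} to $\aleph_\alpha$ copies of $M_p$, with one copy of $q_{p,1}$ of dimension $\aleph_{\beta+1}$ for each $\beta\in S$. The uncountable dimensions of regular types in this model are $\aleph_\alpha$ and the $\aleph_{\beta+1}$ with $\beta\in S$. Thus $I(\aleph_\alpha,T)\ge2^{|\alpha|}$, also after forcing with $\M_\omega$. Lemma \ref{lower} (2) finishes the proof.
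\end{proof}

An $\omega$-stable non-multidimensional theory is narrow, since none of its non-algebraic types is orthogonal to a model. So Propositions \ref{wild}, \ref{notnarrow}, and \ref{isnarrow} prove Theorem C. By Corollary \ref{T3spectrum}, the cardinal $\aleph_\omega$ in Proposition \ref{notnarrow} cannot be lowered in ZFC.

\section{Generalized Borel reducibility}\label{sec_borel}

Let $\kappa=\kappa^{<\kappa}$ be uncountable, and give $\kappa^\kappa$ the bounded topology. Structures with domain $\kappa$ are coded by elements of $\kappa^\kappa$ through their atomic diagrams, as in \cite{FHK,Mor}. A metric structure of density $\kappa$ is coded in the same way. One enumerates a dense subset in order type $\kappa$ and lists the values of the atomic formulas at its finite tuples, using a fixed injection of $\mathbb R$ into $\kappa$. For a first-order or continuous theory $T$, two codes are $\cong_T$-equivalent if they code isomorphic models of $T$, or if neither codes a model of $T$.

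\begin{thm}\label{complete}
Let $\kappa=\kappa^{<\kappa}>\aleph_\omega$. The isomorphism relation of all the structures of size $\kappa$ in a given countable relational language is continuously reducible to $\cong_{T_3^R}$. Hence ${\cong_T}\redub{\cong_{T_3^R}}$ for every countable first-order theory $T$.
\end{thm}

\begin{proof}
By Theorem \ref{isothm}, it is enough to compute a code of $\mathcal M(A^+)$ continuously from $A$. The map $A\mapsto A^+$ is continuous, so we only need to do this for $\mathcal M(A)$.

For $e\in E_\kappa$, $k<\omega$, and $\gamma<\omega_{k+1}$, let $\dot a_{e,k,\gamma}$ name $(e,k,\gamma)$ if this triple belongs to $\dot N_A$, and $(e,k,0)$ otherwise. The clopen events, together with the mixtures of these names along finite clopen partitions, form a dense subset of $\mathcal M(A)$. This subset is indexed by a set of size $\kappa$ that does not depend on $A$. The value of an atomic formula at a finite tuple from it depends on $A$ only through finitely many names $\dot x_e^A$. Each of these depends on one bit of the atomic diagram of $A$. As $\kappa$ is regular, every bounded part of the code is determined by a bounded part of the code of $A$.

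For the last assertion, the codes of models of $T$ form a $\kappa$-Borel set. Replace every structure outside this set by one fixed such structure, and then apply the reduction.
\end{proof}

Theorem \ref{classifiable}, Corollary \ref{T3spectrum}, and Theorem \ref{complete} prove Theorem B.

For a classifiable shallow first-order theory and $\kappa>\cc$, the isomorphism relation is $\kappa$-Borel, while for an unstable theory it is not $\Delta^1_1(\kappa)$ \cite[Theorems 68 and 71]{FHK}. The class $\Delta_1^1(\kappa)$ is closed under Borel preimages, so we obtain the following.

\begin{cor}
If $\kappa=\kappa^{<\kappa}>\aleph_\omega$, then the isomorphism relation of the classifiable shallow continuous theory $T_3^R$ is not $\Delta^1_1(\kappa)$. In particular, it is not Borel reducible to the isomorphism relation of any classifiable first-order theory.
\end{cor}

The second assertion uses that the isomorphism relation of a classifiable first-order theory is $\Delta^1_1(\kappa)$ \cite[Theorem 70]{FHK}.

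\end{document}
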